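\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\frB}{\mathfrak B}
\newcommand{\PF}{{\bf Z}}
\newcommand{\1}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sumtr}{\sideset{}{'}\sum}

\begin{document}

\title[The Gibbs phase rule up to the critical temperature]
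{The Gibbs phase rule up to the critical temperature:
A coarse graining approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Gibbs phase rule in a neighborhood of the Ising model in
dimensions $d\geq2$, and of the planar Potts models, at every subcritical
temperature. The perturbations need have neither a sign nor a symmetry. They
may have infinite range, subject to a first moment condition whose exponent is
optimal.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{The Gibbs phase rule}
Thermodynamics predicts that $k$ phases of a substance coexist on a surface of
codimension $k-1$ in the space of its parameters. Near a point where $q$ phases
coexist, the prediction consists of two claims.

\smallskip
\noindent
(i) {\em Persistence.} A small change of the Hamiltonian moves the coexistence
point without destroying it. All $q$ phases can be recovered by tuning $q-1$
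external fields.

\noindent
(ii) {\em Completeness.} No new phases appear, and each subset of the old ones
coexists on a manifold of the predicted codimension.

\smallskip
Whether this follows from the Gibbs formalism is an old question of Statistical
Mechanics, see \cite{Ru} and \cite[Section~2.6.7]{EFS}. Here is its simplest
instance. Take the Ising model at some temperature below the critical one, and
add a very weak three-spin interaction. Is there still a magnetic field at
which the magnetization jumps? The spin flip symmetry is gone, so that the
location of the jump is unknown, and neither the Lee--Yang theorem nor the
random current representation applies.

We prove (i) and (ii) along the whole coexistence line of the Ising model in
every dimension $d\geq 2$, and at all subcritical temperatures of the planar
Potts models.

\subsection{Other microscopic derivations of the phase rule}
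In spaces of slowly decaying interactions the rule is false \cite{DE,vE}. The
positive results which we know of are of two kinds.

Those of the first kind need a small parameter in the unperturbed model. The
Pirogov--Sinai theory \cite{PS}, completed by Zahradn\'\i k \cite{Z}, gives (i)
and (ii) for finite range interactions at very low temperature. Park \cite{Pa}
extended it to interactions with a sufficiently fast power law decay. In other
versions the small parameter is the inverse range of a Kac potential
\cite{LMP}. These methods do not reach the neighborhood of the critical point.

Those of the second kind hold at all subcritical temperatures, but for special
perturbations. The invariant Gibbs states of the unperturbed models were
classified in \cite{Bo2,CDIV}. Ott \cite{O} proved that the Ising pressure is
analytic in the temperature, and D'Alimonte and Gassmann \cite{DG} did the same
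for the spontaneous magnetization. Ding, Liu and Xia \cite{DLX} showed that in
three dimensions long range order survives a weak symmetric random field. Jiang
and Lang \cite{JL} recently obtained non-uniqueness for the antiferromagnet in
a weak field, that is, for the ferromagnet in a staggered field. In all these
cases the couplings remain ferromagnetic, and a symmetry locates the
transition. To our knowledge, for general finite range perturbations (i) was
open outside the low temperature regime, even for the square lattice Ising
model.

Our starting point is the renormalization used by Bodineau, Ioffe and Velenik
\cite{BIV} in their derivation of the Winterbottom construction, which builds
on Pisztora's coarse graining \cite{Pi}. The random cluster measure forgets its
boundary conditions even when the spins do not. The long range order is then
carried by mesoscopic phase labels, and the interfaces between labels are as
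rare as at very low temperature. In \cite{BIV} this is used to handle a
symmetry breaking field on a wall. We use it to handle symmetry breaking in the
bulk. For that purpose the decoupling estimates have to be turned into exact
identities.

\subsection{Microscopic model: Bulk phases}
Let $d,q\geq 2$. The spins $\sigma_x$, $x\in\bbZ^d$, take values in
$\bbZ_q=\bbZ/q\bbZ$. The Potts model has the formal Boltzmann weight
\[
\exp\Big\{\beta\sum_{\langle x,y\rangle}\1_{\{\sigma_x=\sigma_y\}}\Big\},
\]
where the sum is over nearest neighbors. The case $q=2$ is the Ising model. We
write $\mu^i$ for the infinite volume state with constant boundary condition
$i$. These states are extremal and translation invariant, and
\begin{equation}\label{mstar}
\mu^i(\sigma_0=j)=m^*\1_{\{i=j\}}+\frac{1-m^*}{q},
\end{equation}
where $m^*>0$ for $\beta>\beta_c(d,q)$.

\subsection{Microscopic model: Perturbations}\label{ss_pert}
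Fix a period $N\geq1$. Interactions and spin measures are called {\em
invariant} if they are invariant under $N\bbZ^d$. An interaction
$\Phi=(\Phi_X)$ assigns to each finite non-empty $X\subset\bbZ^d$ a function of
the spins in $X$. Let $\frB_a$ be the Banach space of real invariant
interactions with norm
\begin{equation}\label{norm}
\|\Phi\|=\max_x\sum_{X\ni x}(1+\diam X)\,e^{a|X|}\,\|\Phi_X\|_\infty .
\end{equation}
Distances and diameters refer to the supremum norm. For every $a$ this space
contains all finite range interactions, and all pair interactions decaying like
$|x-y|^{-s}$ with $s>d+1$.

The perturbed model has the formal weight
\[
\exp\Big\{\beta\sum_{\langle x,y\rangle}\1_{\{\sigma_x=\sigma_y\}}
+\sum_X\Phi_X(\sigma)\Big\}.
\]
Let $\psi(\Phi)$ be its pressure per site and $\cG(\Phi)$ its set of invariant
Gibbs measures. The extreme points of $\cG(\Phi)$ are the {\em pure phases}.
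Put
\[
A_\Psi=N^{-d}\sum_{x\in\{0,\dots,N-1\}^d}\ \sum_{X\ni x}\frac{\Psi_X}{|X|}.
\]
The function $\psi$ is convex and $1$-Lipschitz. By the variational principle
\cite[Chapters 15 and 16]{Ge}, the map $\mu\mapsto(\Psi\mapsto\mu(A_\Psi))$ is
an affine bijection from $\cG(\Phi)$ onto the set of subgradients of $\psi$ at
$\Phi$. This is usually stated for the space of absolutely summable
interactions. It carries over to $\frB_a$, because $\frB_a$ is dense in that
space and $\psi$ is Lipschitz there.

\subsection{The result}
We need two properties of the unperturbed model.

\smallskip
\noindent
{\bf (A)}\quad The random cluster measure at inverse temperature $\beta$ is
exponentially weak mixing, and Pisztora's coarse graining holds.

\smallskip
\noindent
The precise statements are {\bf (A1)} and {\bf (A2)} below. Both are known for
{\em every $\beta>\beta_c$ when $q=2$ or $d=2$}. In these cases the next
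theorem is therefore unconditional.

\begin{thm}\label{thm_A}
There is $a=a(d,q)$ with the following property. Assume {\bf (A)}. Then there
exist an open ball $\cU\subset\frB_a$ centered at $0$, a covering of $\cU$ by
relatively closed sets $\cU^i\ni0$, $i\in\bbZ_q$, and measures $\mu^i_\Phi$,
$\Phi\in\cU^i$, such that:
\begin{enumerate}
\item $\mu^i_0=\mu^i$, and for $\Phi,\Phi'\in\cU^i$ and $\Psi\in\frB_a$,
\[
|\mu^i_\Phi(A_\Psi)-\mu^i_{\Phi'}(A_\Psi)|\leq C\|\Phi-\Phi'\|\,\|\Psi\| .
\]
\item The measures $\mu^i_\Phi$ with $i\in I(\Phi):=\{i:\Phi\in\cU^i\}$ are
distinct, and they are all the pure phases of $\Phi$.
\item For each non-empty $I\subset\bbZ_q$, the set
$\cM_I=\{\Phi\in\cU:I(\Phi)=I\}$ is a non-empty $C^1$ submanifold of
codimension $|I|-1$. Its tangent space at $\Phi$ consists of those $\Psi$ for
which $\mu^i_\Phi(A_\Psi)$ does not depend on $i\in I$.
\end{enumerate}
\end{thm}

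The description of the tangent space is the Clausius--Clapeyron relation. For
the Ising model, write the spins as $\pm1$ and let $M$ be the one-body
interaction $M_{\{x\}}=\sigma_x$.

\begin{thm}\label{thm_B}
Let $q=2$, $d\geq2$ and $\beta>\beta_c$. There are $\gep,h_0>0$ and a $C^1$
function $h_c:\{\|\Phi\|<\gep\}\to(-h_0,h_0)$ such that the following holds for
$|h|\leq h_0$.
\begin{enumerate}
\item If $h\neq h_c(\Phi)$, then $\Phi+hM$ has exactly one invariant Gibbs
measure. Its magnetization per site has the sign of $h-h_c(\Phi)$.
\item If $h=h_c(\Phi)$, then $\Phi+hM$ has exactly two pure phases. Their
magnetizations per site are $\pm m^*+O(\|\Phi\|)$.
\end{enumerate}
If $\Phi$ is preserved by the spin flip, possibly composed with a translation,
then $h_c(\Phi)=0$.
\end{thm}

\begin{remark}
The power of $\diam X$ in \eqref{norm} cannot be lowered. Add to the Ising model
an antiferromagnetic coupling $\lambda|x-y|^{-s}$. If $d<s\leq d+1$, the
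spontaneous magnetization vanishes for every $\lambda>0$ and every $\beta$
\cite{BCK}. If $s>d+1$ and $\beta>\beta_c$, Theorem~\ref{thm_B} shows that it
is positive for small $\lambda$.
\end{remark}

\subsection{Structure of the paper and further remarks}
Section~\ref{s_FK} collects what we need about the FK measure and its dynamics.
In Section~\ref{s_ren} we define the phase labels and write the differences of
spins as functions of independent variables, with sparse regions of dependence.
Two ideas there are borrowed. Generating such regions by a space-time coarse
graining of the Glauber dynamics is due to Ott \cite{O}. Coloring each cluster
relative to a parent cluster is due to Ray and Spinka \cite{RS}.

In Section~\ref{s_proofs} the labels are treated as spins of a contour model.
An interaction term is attached to a contour only if the contour meets it or
separates its sites, and this is why one moment of the diameter suffices. The
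stable phases are then identified by the induction of \cite{Z}, in the form
given in \cite{BI}.

The radius of $\cU$ depends on $\beta$ and $N$. We say nothing about
non-invariant Gibbs states, and we do not claim that the factor $e^{a|X|}$ is
optimal.

\section{FK Representation}\label{s_FK}

\subsection{Representation of the bulk states}
We refer to \cite{Gr} for the standard facts below. For a box
$Q\subset\bbZ^d$ let $E(Q)$ be the set of nearest neighbor edges with both ends
in $Q$. Let $\phi^\pi_Q$ be the random cluster measure on $E(Q)$ with
parameters $p=1-e^{-\beta}$ and $q$, and with boundary condition $\pi$. These
measures have the domain Markov property. They lie stochastically between the
free measure $\phi^{\rm f}_Q$ and the wired measure $\phi^{\rm w}_Q$. Put
$Q_n=\{-n,\dots,n\}^d$.

\smallskip
\noindent
{\bf (A1)}\quad There are $C,c>0$ such that, for all $n$ and all edges $e\ni0$,
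\[
\phi^{\rm w}_{Q_n}(e\text{ is open})-\phi^{\rm f}_{Q_n}(e\text{ is open})
\leq Ce^{-cn}.
\]
For $q=2$, $d\geq3$ and $\beta>\beta_c$ this follows from the ratio weak mixing
proved in \cite{DGR}. For $d=2$ and $\beta>\beta_c$ it follows from the
exponential decay of dual connections \cite{BD}, see \cite{Al}.

Under {\bf (A1)} there is a unique infinite volume measure $\phi$, and it is
ergodic. Let $Q'\subset Q$ be a box at distance $n$ from the complement of $Q$.
Monotone coupling gives
\begin{equation}\label{TV}
\big\|\phi^\pi_Q-\phi\big\|_{{\rm TV},\,E(Q')}\leq C|Q'|e^{-cn}
\qquad\text{for all }\pi .
\end{equation}
To sample $\mu^i$, one samples $\omega$ from $\phi$, gives the color $i$ to the
infinite cluster, and gives independent uniform colors to the finite clusters.
In particular $m^*=\phi(0\leftrightarrow\infty)$.

\subsection{Relaxation of the dynamics}
Attach to the edges independent Poisson clocks of rate one, each ring carrying
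an independent uniform mark $u\in[0,1]$. The chain in $Q$ with boundary
condition $\pi$ keeps the edges outside $E(Q)$ equal to $\pi$. At a ring of
$e\in E(Q)$, the edge $e$ becomes open if $u\leq p'$ and closed otherwise. Here
$p'=p$ if the ends of $e$ are connected without using $e$, and
$p'=p/(p+q(1-p))$ if they are not. This rule is monotone and preserves
$\phi^\pi_Q$.

The {\em upper chain} in $Q$ is the wired chain started with all edges open.
The {\em lower chain} is the free chain started with all edges closed. A chain
in a larger box, driven by the same clocks and started no later, stays between
the two.

Let $\delta(n,t)$ be the maximum, over $e\ni 0$, of the probability that the
upper and lower chains in $Q_n$ differ at $e$ after time $t$. It is
non-increasing in $n$ and in $t$. The next lemma is the argument of Martinelli
and Olivieri \cite{MO}, as adapted to the FK model by Harel and Spinka
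\cite{HS}.

\begin{lem}\label{l_dyn}
Under {\bf (A1)}, $\delta(L,L)\leq Ce^{-c\sqrt L}$.
\end{lem}

\begin{proof}
Let $m\leq n$. Run in $Q_{2n}$ the upper chain, the lower chain and a
stationary wired chain $\omega_t$. Let $F$ be the event that the first two
differ somewhere in $E(Q_m)$ at time $t$. Then $\bbP(F)\leq Cm^d\delta(n,t)$.
Given $F$, they differ at $e$ at time $2t$ with probability at most
$\delta(n,t)$.

Start at time $t$ the wired and the free chain in $Q_m$, both from $\omega_t$.
These two chains are ordered. Off $F$, they enclose the upper and lower chains
of $Q_{2n}$. The law of $\omega_t$ on $E(Q_m)$ lies between
$\phi^{\rm f}_{Q_m}$ and $\phi^{\rm w}_{Q_m}$. By monotonicity and {\bf (A1)},
the two new chains thus differ at $e$ with probability at most $Ce^{-cm}$.
Hence
\[
\delta(2n,2t)\leq Cm^d\delta(n,t)^2+Ce^{-cm}.
\]
Take $m=\lceil 2x/c\rceil$. For $x$ larger than some $x_0$ and $n\geq m$, the
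bound $\delta(n,t)\leq e^{-x}$ then implies $\delta(2n,2t)\leq e^{-3x/2}$. By
{\bf (A1)} and the convergence of finite chains, there are
$n_0\geq 2x_0/c+1$ and $t_0$ with $\delta(n_0,t_0)\leq e^{-x_0}$. Therefore
$\delta(2^kn_0,2^kt_0)\leq\exp\{-x_0(3/2)^k\}$. This suffices, since
$3/2>\sqrt2$.
\end{proof}

\section{Renormalization}\label{section_ren}\label{s_ren}

\subsection{Good blocks}
Fix a large multiple $L$ of $N$. We call the points of the original lattice
{\em vertices}, and those of the renormalized lattice $\bbZ^d$ {\em sites}. The
site $z$ stands for the block $B_z=Lz+\{0,\dots,L-1\}^d$. We write
$B(A)=\bigcup_{z\in A}B_z$, and $\hat x$ for the site whose block contains $x$.
The set of sites within distance $r$ of $A$ is $A^{[r]}$.

For sets of sites, {\em connected}, {\em component} and {\em separate} refer to
nearest neighbor paths. The prefix $*$ refers to paths whose steps have
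supremum norm one. We use two standard facts, see \cite{T}.

\smallskip
\noindent
{\bf (T1)}\quad If $\cK$ is finite and $*$-connected, and $\cV$ is a component
of $\bbZ^d\setminus\cK$, then $\cV\cap\cK^{[1]}$ is connected.

\noindent
{\bf (T2)}\quad If a finite set separates two sites, then so does one of its
$*$-components.

\smallskip
A site $z$ is {\em good} in $\omega$ if the restriction of $\omega$ to
$B(z^{[2]})$ has a cluster $C_z$ meeting every block $B_y$, $y\in z^{[1]}$, and
all its other clusters which meet $B(z^{[1]})$ have diameter less than
$\sqrt L$.

\smallskip
\noindent
{\bf (A2)}\quad $m^*>0$, and there are $C,c>0$ such that
$\phi(0\text{ is not good})\leq C\exp(-L^c)$ for all $L$.

\smallskip
\noindent
For $d\geq3$ this is Pisztora's estimate \cite{Pi}, valid above the slab
threshold. For $q=2$ that threshold equals $\beta_c$ \cite{Bo1}. For $d=2$ and
$\beta>\beta_c$ it again follows from the exponential decay of dual connections
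\cite{BD}, see \cite{CM}.

If $z$ is good, then any vertex of $B(z^{[1]})$ whose cluster in $\omega$ has
diameter at least $\sqrt L$ belongs to $C_z$. Consequently $C_z$ and $C_{z'}$
share a vertex whenever $z,z'$ are good neighbors.

\begin{lem}\label{l_shield}
Let $\cK$ be finite and $*$-connected. Suppose that all sites of the collar
$\cK^{[1]}\setminus\cK$ are good in $\omega$.
\begin{enumerate}
\item For each component $\cV$ of $\bbZ^d\setminus\cK$, the sets $C_y$,
$y\in\cV\cap\cK^{[1]}$, lie in one cluster $C(\cV)$. No other cluster meets
both $B(\cK)$ and $B(\cV\setminus\cK^{[1]})$.
\item Two vertices of $B(\cK^{[1]})$ which are connected in $\omega$ are
connected inside $B(\cK^{[3]})$.
\end{enumerate}
\end{lem}

\begin{proof}
By {\bf (T1)}, the sets $C_y$, $y\in\cV\cap\cK^{[1]}$, are connected to each
other inside $B(\cK^{[3]})$. An open path from $B(\cK)$ to
$B(\cV\setminus\cK^{[1]})$ has diameter at least $L$. Its last vertex $x$ in
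$B(\cK^{[1]})$ has $\hat x\in\cV\cap\cK^{[1]}$, so $x\in C_{\hat x}$. This
proves (1).

For (2), consider an excursion of an open path outside $B(\cK^{[1]})$. Let
$x,x'\in B(\cK^{[1]})$ be the vertices just before and just after it. Then
$\hat x$ and $\hat x'$ are collar sites in the same component $\cV$. If the
excursion leaves $B(\cK^{[3]})$, then $x\in C_{\hat x}$ and
$x'\in C_{\hat x'}$. It can therefore be replaced by an open path inside
$B(\cK^{[3]})$.
\end{proof}

\subsection{Mesoscopic phase labels}
The {\em label} $S_z\in\bbZ_q$ is the most frequent color in $B_z$. In case of
a tie, we take the tied color which occurs first in the lexicographic order of
$B_z$. Adding a constant to all spins adds the same constant to all labels. We
call $z$ an {\em interface site} if $S_z\neq S_{z'}$ for some neighbor $z'$.
The following is the analog of the domination estimate for phase labels in
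\cite{BIV}.

\begin{lem}\label{l_labels}
There are numbers $\eta_L\to0$ such that, for all finite $A$,
\[
\mu^0(\text{all sites of $A$ are interface sites})\leq\eta_L^{|A|}.
\]
\end{lem}

\begin{proof}
Call $z$ regular if it is good and each block $B_y$, $y\in z^{[1]}$, has at
least $m^*L^d/2$ vertices connected to the boundary of $B(z^{[2]})$. These
vertices belong to $C_z$. By {\bf (A2)}, the ergodic theorem and \eqref{TV},
the site $z$ is regular with probability $1-o(1)$, uniformly in the
configuration outside $B(z^{[3]})$.

Condition on $\omega$, and let $z$ be regular and $y\in z^{[1]}$. The vertices
of $B_y\setminus C_z$ lie in clusters of diameter less than $\sqrt L$. The
number of them receiving a given color has variance at most $CL^{3d/2}$, and
its mean is the same for all colors. Except with probability $O(L^{-d/2})$,
these numbers differ by less than $m^*L^d/2$ in each of the $3^d$ blocks. All
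these blocks are then labeled by the color of $C_z$, and $z$ is not an
interface site. The exceptional event involves only clusters contained in
$B(z^{[2]})$.

It remains to apply these two bounds to a subset of $A$ with at least
$7^{-d}|A|$ sites at mutual distances at least $7$.
\end{proof}

\subsection{Decoupling theorem for mesoscopic phase labels}

\begin{thm}\label{t_code}
There is $C_0=C_0(d)$ with the following property. Assume {\bf (A)} and let
$\theta\in(0,1)$. For all large $L$ there are i.i.d.\ variables
$\xi=(\xi_z)_{z\in\bbZ^d}$, a configuration $\sigma(\xi)$ of law $\mu^0$, and
almost surely finite $*$-connected sets $D_z(\xi)\supset z^{[1]}$. They are
covariant under the shifts of the renormalized lattice, and satisfy:

\smallskip
\noindent
{\bf (L)}\quad For finite $A$, the event $\{D_z=A\}$ is determined by
$(\xi_y)_{y\in A}$. On this event, so are the differences
$\sigma_x-\sigma_{x'}$ for $x,x'\in B(z^{[1]})$.

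\smallskip
\noindent
{\bf (D)}\quad For finite sets $Y\subset Y'$ and $\Sigma$,
\[
\bbP\Big(\text{all sites of $Y'\setminus Y$ are interface sites},\
\bigcup_{z\in Y'}D_z=\Sigma\Big)\leq C_0^{|\Sigma|}\,
\theta^{|\Sigma|-C_0|Y|}.
\]
\end{thm}

\begin{proof}
The variable $\xi_z$ consists of the marked clocks of the edges whose
lexicographically smaller end is in $B_z$, together with independent uniform
variables $\chi_x\in\bbZ_q$, $x\in B_z$.

\smallskip
\noindent
{\em Step 1: calm cells.}
For $j\geq0$ let $\Delta_j=[-(j+1)L,-jL]$. Start the upper and lower chains in
$B(z^{[4]})$ at time $-(j+2)L$. The cell $(z,j)$ is {\em calm} if, throughout
$\Delta_j$, they agree on $E(B(z^{[3]}))$ and $z$ is good for them.

A stationary wired chain runs between the two. So at a fixed time of $\Delta_j$
the requirement fails with probability at most $C\exp(-L^c)$, by
Lemma~\ref{l_dyn}, {\bf (A2)} and \eqref{TV}. A failure is visible either at
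the end of $\Delta_j$ or just before a ring in $\Delta_j$. Passing to all times
thus costs a factor $CL^{d+1}$. Calmness has a range of dependence which does
not depend on $L$. After enlarging $\eta_L\to0$, we conclude that any $k$ given
cells are all non-calm with probability at most $\eta_L^k$.

Let $\cK_z$ consist of the {\em seeds} $z^{[1]}\times\{0\}$ and of all cells
joined to them by $*$-paths of non-calm cells. For large $L$ it is almost
surely finite. Let $D_z$ be the $5$-neighborhood of its projection on $\bbZ^d$.
Exploring $\cK_z$ uses only the variables $\xi_y$, $y\in D_z$. This proves the
first part of {\bf (L)}.

We prove {\bf (D)}, taking $C_0\geq\kappa:=13^d$. We may suppose that
$n=|\Sigma|-\kappa|Y|$ is positive. Let $k$ be the number of cells of
$\bigcup_{z\in Y'}\cK_z$ other than seeds. On the event in {\bf (D)} we have
$n\leq\kappa(|Y'\setminus Y|+k)$, and there are at most $|\Sigma|$ seeds. If
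$|Y'\setminus Y|\geq n/(2\kappa)$, Lemma~\ref{l_labels} bounds the probability
by $\eta_L^{n/(2\kappa)}$. Otherwise $k\geq n/(2\kappa)$. Each $*$-component of
$\bigcup\cK_z$ contains a seed, so this set has at most $C(d)^{|\Sigma|+k}$
possible values. The probability is then at most
\[
\sum_{k\geq n/(2\kappa)}C(d)^{|\Sigma|+k}\eta_L^k .
\]
Both bounds give {\bf (D)} for large $L$.

\smallskip
\noindent
{\em Step 2: the edges.}
For a box $Q\supset B(D_z)$, let $(\omega^Q_t)_{t\leq0}$ be the stationary
wired chain in $Q$, built from the clocks by coupling from the past. Let $\cK$
be a $*$-component of the slice $\{y:(y,j)\in\cK_z\}$. We claim that during
$\Delta_j$ the restriction of $\omega^Q$ to $E(B(\cK^{[3]}))$ is determined by
$(\xi_y)_{y\in D_z}$, and does not depend on $Q$.

We argue by downward induction on $j$. If $y$ is in the collar of $\cK$, then
$(y,j)$ is calm. Hence $y$ is good during $\Delta_j$, and the claim holds for
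the edges of $E(B(y^{[3]}))$. Call the remaining edges of $E(B(\cK^{[3]}))$
inner. Both ends of an inner edge $e$ are in $B(\cK)$. If $x$ is one of them,
then the cell $(\hat x,j+1)$ is calm or belongs to $\cK_z$. In either case the
state of $e$ at the beginning of $\Delta_j$ is determined. Closing $e$ does not
affect the goodness of the collar. By Lemma~\ref{l_shield}(2), an update of $e$
therefore depends only on its mark and on the current configuration in
$B(\cK^{[3]})$. Going through the finitely many rings proves the claim.

It follows that $\omega=\lim_{Q\uparrow\bbZ^d}\omega^Q_0$ exists, is covariant
and has law $\phi$. From now on, $\cK$ denotes the $*$-component of the slice
$j=0$ which contains $z^{[1]}$. Its collar is good in $\omega$, and the
restriction of $\omega$ to $B(\cK^{[3]})$ is determined by
$(\xi_y)_{y\in D_z}$.

\smallskip
\noindent
{\em Step 3: the spins.}
The {\em root} $r(C)$ of a finite cluster $C$ is its lexicographically largest
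vertex. Let $y$ be the first good site on the ray
$\{\widehat{r(C)}+ke_1:k\geq0\}$. The {\em parent} of $C$ is the cluster
containing $C_y$. It meets $B_{y+e_1}$, so it reaches farther than $C$ in the
direction $e_1$. In particular the parent relation has no cycles.

Let $\cV_\infty$ be the infinite component of $\bbZ^d\setminus\cK$. Let
$C\neq C(\cV_\infty)$ be a cluster meeting $B(\cK)$. By
Lemma~\ref{l_shield}(1) it avoids $B(\cV_\infty\setminus\cK^{[1]})$, so it is
finite. We show that $r(C)\in B(\cK^{[1]})$. If not, then
$\widehat{r(C)}\in\cV\setminus\cK^{[1]}$ for a finite component $\cV$, and so
$C=C(\cV)$. The ray from $\widehat{r(C)}$ meets a collar site $y\in\cV$, and
$C_y\subset C$ reaches beyond $r(C)$. This is absurd.

Since the collar is good, the site $y$ defining the parent of $C$ lies in
$\cK^{[1]}$. Thus the parent again meets $B(\cK)$. So the line of ancestors of
any cluster meeting $B(\cK)$ reaches $C(\cV_\infty)$ in finitely many steps. By
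Lemma~\ref{l_shield}(2), the roots met along the way are determined by the
restriction of $\omega$ to $B(\cK^{[3]})$.

As $z$ is arbitrary, the clusters of any two adjacent vertices have a common
ancestor. Hence every line of ancestors ends at the infinite cluster. Give this
cluster the color $0$, and set
\[
\sigma(C)=\sigma(\text{parent of }C)+\chi_{r(C)} .
\]
Given $\omega$, the colors of the finite clusters are independent and uniform,
so $\sigma$ has law $\mu^0$. For $x\in B(z^{[1]})$, the difference
$\sigma_x-\sigma(C(\cV_\infty))$ is the sum of $\chi$ over the roots found
above. This completes the proof of {\bf (L)}.
\end{proof}

\section{The proofs}\label{s_proofs}

The constants are chosen in the following order. A number $K\geq8d+1$,
depending only on $d$ and $q$, is specified in Subsection~\ref{ss_reg}.
Lemma~\ref{l_weights} fixes $\theta$ and $a$ in terms of $d,q,K$.
Theorem~\ref{t_code} then fixes $L$, and we put $\gep_0=(64dL^d)^{-1}$. We
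allow complex interactions, with the norm \eqref{norm}. A primed sum runs over
equivalence classes under the shifts of the renormalized lattice.

\subsection{The polymer representation}
For a finite non-empty set of sites $Y$, let $\Phi^Y$ be the sum of the
$\Phi_X$ with $\{\hat x:x\in X\}=Y$. For a cube of sites $\Lambda$ put
$\Lambda^\circ=\{z:z^{[1]}\subset\Lambda\}$ and
\[
\PF^i_\Lambda(\Phi)=\sum_{j\in\bbZ_q}\mu^j\Big(
\1_{\{S\equiv i\text{ on }\Lambda\setminus\Lambda^\circ\}}
\exp\sum_{Y\subset\Lambda}\Phi^Y\Big).
\]
For real $\Phi$, the function $\log\PF^i_\Lambda$ is convex. Changing the
boundary condition, or fixing the spins in the outer layer of blocks, changes a
partition function by a factor of surface order. By the DLR equations,
\begin{equation}\label{pressure}
\lim_{\Lambda\uparrow\bbZ^d}\frac1{|\Lambda|}\log\PF^i_\Lambda(\Phi)
=P(\Phi):=L^d\big(\psi(\Phi)-\psi(0)\big).
\end{equation}

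We now work on the probability space of Theorem~\ref{t_code}. For
$s:\bbZ^d\to\bbZ_q$ let $\sigma^s_x=\sigma_x-S_{\hat x}+s_{\hat x}$. A {\em
bond} $b$ is a pair of neighboring sites, and $\nabla_b$ is the increment along
$b$. Define
\[
g^s_b=\1_{\{\nabla_bS=\nabla_bs\}}-\1_{\{\nabla_bs=0\}},
\qquad f^s_Y=e^{\Phi^Y(\sigma^s)}-1 .
\]
Note that $|g^s_b|\leq\1_{\{\nabla_bS\neq0\}}$. If $\nabla s=\nabla S$ on
$\Lambda$, then $s=S+j$ on $\Lambda$ for some $j$, and $\sigma^s=\sigma+j$ on
$B(\Lambda)$. Since $\sigma+j$ has law $\mu^j$,
\begin{equation}\label{expand}
\PF^i_\Lambda=\sum_{s\equiv i\text{ off }\Lambda^\circ}\bbE\Big[
\prod_{b\subset\Lambda}\big(\1_{\{\nabla_bs=0\}}+g^s_b\big)
\prod_{Y\subset\Lambda}\big(1+f^s_Y\big)\Big].
\end{equation}

We expand the products and sum over the values of the sets $D_z$. The terms are
indexed by {\em diagrams}. A diagram consists of
\begin{itemize}
\item a function $s$, and a finite set of bonds $\cB$ containing all $b$ with
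$\nabla_bs\neq0$;
\item a finite family $\cY$ of finite non-empty sets of sites;
\item a finite $*$-connected set $A_z\supset z^{[1]}$ for each $z$ in the {\em
base}, which is the union of the members of $\cB$ and of $\cY$.
\end{itemize}
Its {\em support} is $\bigcup_zA_z$, and its weight is
\begin{equation}\label{weight}
\bbE\Big[\prod_{b\in\cB}g^s_b\prod_{Y\in\cY}f^s_Y
\prod_{z}\1_{\{D_z=A_z\}}\Big].
\end{equation}

The $*$-components of the support are called {\em islands}. An island $J$ is
{\em linked} to a set $Y$ if it meets $Y$ or separates two sites of $Y$. A {\em
polymer} $\gamma$ is a non-empty diagram whose function $s_\gamma$ vanishes at
infinity, and whose islands and sets $Y\in\cY$ form a connected graph under
linking. We write $|\gamma|=|\supp\gamma|$. We denote by $w^j(\gamma)$ the
weight \eqref{weight} computed with $s=s_\gamma+j$. The function $s_\gamma$ is
constant on each component of the complement of $\supp\gamma$.

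Two polymers are {\em compatible} if their supports are at distance at least
$2$, and each support lies in a single component of the complement of the
other.

\begin{lem}\label{l_dec}
Diagrams with $s=i$ at infinity are in bijection with finite compatible
families of polymers. Under this bijection $s=i+\sum_\gamma s_\gamma$, and the
weight of the diagram is
\begin{equation}\label{factor}
\prod_\gamma w^{i(\gamma)}(\gamma),\qquad
i(\gamma)=i+\sum_{\gamma'\neq\gamma}s_{\gamma'}(\supp\gamma).
\end{equation}
\end{lem}

\begin{proof}
Split a diagram according to the components of its link graph. The bonds of a
unit square which belong to $\cB$ lie in one island. So the restriction of
$\nabla s$ to a component sums to zero around each unit square. It is therefore
the gradient of a unique function $s_\gamma$ vanishing at infinity.

Let $J$ be an island of $\gamma$, and let $\gamma'\neq\gamma$. Each island of
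$\gamma'$ lies in one component of $\bbZ^d\setminus J$, because its
$1$-neighborhood is connected and avoids $J$. So does each set $Y$ of
$\gamma'$, because it is not linked to $J$. An island linked to $Y$ meets every
connected set containing $Y$, so it lies in the same component as $Y$. Thus $J$
does not separate $\supp\gamma'$. By {\bf (T2)}, neither does $\supp\gamma$.
The polymers are therefore compatible. Conversely, superposing compatible
polymers merges no islands and creates no links.

On $\supp\gamma$ we have $s=s_\gamma+i(\gamma)$. By {\bf (L)}, the product of
the factors of \eqref{weight} belonging to $\gamma$ is a function of
$(\xi_y)_{y\in\supp\gamma}$. Independence gives \eqref{factor}.
\end{proof}

The finite components of $\bbZ^d\setminus\supp\gamma$ are the {\em holes} of
$\gamma$. Let $\bar\gamma$ be the union of the support and the holes, and
define $\bar J$ likewise for an island. By {\bf (T2)},
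$\bar\gamma=\bigcup_J\bar J$. We say that $\gamma$ {\em is in} $V$ if
$\bar\gamma^{[1]}\subset V$. Two polymers are compatible if and only if either
$\bar\gamma$ and $\bar\gamma'$ are at distance at least $2$, or one polymer is
in a hole of the other. In the first case we call them {\em mutually external}.

For finite $V$, let $Z^i(V)$ be the sum of \eqref{factor} over compatible
families of polymers in $V$. It is an entire function of finitely many
$\Phi_X$. Singling out the polymers which are in no hole of another one, we get
\begin{equation}\label{rec}
Z^i(V)=\sum_{\Gamma}\prod_{\gamma\in\Gamma}\Big(w^i(\gamma)
\prod_{H\text{ hole of }\gamma}Z^{i+s_\gamma(H)}(H)\Big),
\end{equation}
where $\Gamma$ runs over the mutually external families in $V$. Whenever the
denominators do not vanish, put
\[
\rho^i(\gamma)=\prod_{H:\,s_\gamma(H)\neq0}
\frac{Z^{i+s_\gamma(H)}(H)}{Z^i(H)},\qquad W^i=w^i\rho^i .
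\]

For a weight $W$ and a class $\cP$ of polymers, let $\Xi(\cP;W)$ be the sum of
$\prod W(\gamma)$ over the compatible families from $\cP$. We write $\Xi(V;W)$
when $\cP$ is the class of polymers in $V$. It obeys \eqref{rec} with $W$ in
place of $w^i$ and with $\Xi(H;W)$ in every hole. By induction on $|V|$,
\begin{equation}\label{ZXi}
Z^i(V)=\Xi(V;W^i),
\end{equation}
provided that $\rho^i$ is defined for all polymers in $V$.

Let $\cP_\Lambda$ be the class of polymers whose base is contained in $\Lambda$
and for which $s_\gamma=0$ off $\Lambda^\circ$. The set
$\bbZ^d\setminus\Lambda^\circ$ is connected, and the gradients
$\nabla s_\gamma$ have disjoint supports. So a diagram occurs in \eqref{expand}
exactly when all its polymers belong to $\cP_\Lambda$. If
$\gamma\in\cP_\Lambda$ and $s_\gamma(H)\neq0$, then $H\subset\Lambda^\circ$,
and every polymer in $H$ belongs to $\cP_\Lambda$. In the other holes the label
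does not change. The same induction therefore gives
\begin{equation}\label{true}
\PF^i_\Lambda=\Xi(\cP_\Lambda;W^i),
\end{equation}
provided that $Z^i(H)\neq0$ for all $H\subset\Lambda^\circ$.

\subsection{The bound on the weights}
For each $Y$ choose, covariantly, a smallest connected set $T(Y)\supset Y$. It
has at most $d|Y|(1+\diam Y)$ sites. For a finite $*$-connected set $J$, viewed
as an island, put $T(J)=\bar J^{[1]}$. It is connected and has at most
$(3|J|)^d$ sites. Observe that
\begin{equation}\label{link}
J\text{ is linked to }Y\quad\Longrightarrow\quad
J\cap T(Y)\neq\emptyset\ \text{ and }\ Y\cap T(J)\neq\emptyset .
\end{equation}
Let $T(\gamma)$ be the union of the sets $T(J)$ and $T(Y)$ over the islands and
the sets of $\gamma$. It is connected and contains $\bar\gamma^{[1]}$. For a
shift invariant weight $W$ define
\[
|W|_k=\sumtr_{\gamma}|T(\gamma)|\,e^{k|\gamma|}\,|W(\gamma)| .
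\]

\begin{lem}\label{l_weights}
One can choose $\theta$ and $a$, depending only on $d,q,K$, so that
$|w^j|_K\leq1/4$ for all $j$ and all complex $\Phi$ with $\|\Phi\|<4\gep_0$.
\end{lem}

\begin{proof}
Fix the support $\Sigma$ and the family $\cY$. There are at most
$(q+1)^{d|\Sigma|}$ choices of $(s_\gamma,\cB)$. Since
$\|\Phi^Y\|_\infty\leq1$, we have $|f^s_Y|\leq2\|\Phi^Y\|_\infty$. The
integrand in \eqref{weight} vanishes unless both ends of each $b\in\cB$ are
interface sites. Sum over the sets $A_z$, and apply {\bf (D)} to the union of
$\cY$ and to the base. We find that the sum of $e^{K|\gamma|}|w^j(\gamma)|$
over the polymers with the given $\Sigma$ and $\cY$ is at most
$\prod_Ju(J)\prod_Yu(Y)$, where
\[
u(J)=\big((q+1)^dC_0e^K\theta\big)^{|J|},\qquad
u(Y)=2\theta^{-C_0|Y|}\|\Phi^Y\|_\infty .
\]
Choose $\theta$ so small that the first inequality below holds, the sum being
over all finite $*$-connected sets. Put $a=1+C_0\log(1/\theta)$, which gives
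the second:
\begin{equation}\label{alphas}
\sumtr_J|T(J)|e^{|J|}u(J)\leq\frac18,\qquad
\sumtr_Y|T(Y)|e^{|Y|}u(Y)\leq2dL^d\|\Phi\|\leq\frac18 .
\end{equation}

Let $v,v'$ denote objects of either type. By \eqref{link}, at most
$|v|\,|T(v')|$ translates of $v'$ are linked to $v$. Hence
\[
\sum_{v'\text{ linked to }v}u(v')e^{|v'|}\leq|v| .
\]
Let $G_n(v)$ be the sum of $\prod u$ over the families which have a spanning
tree of links, rooted at $v$, of depth at most $n$. Then $G_0=u$ and
\[
G_n(v)\leq u(v)\exp\sum_{v'\text{ linked to }v}G_{n-1}(v').
\]
By induction $G_n(v)\leq u(v)e^{|v|}$ for all $n$. Finally, bound $|T(\gamma)|$
by $\sum_v|T(v)|$, and root the family at $v$ in the term indexed by $v$. This
shows that $|w^j|_K$ is at most the total of the two sums in \eqref{alphas}.
\end{proof}

\subsection{The cluster expansion}
Let $|\partial V|$ be the number of bonds with exactly one end in $V$.

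\begin{lem}\label{l_cluster}
There is a holomorphic function $F$ on the ball $\{|W|_1<1\}$, real for real
$W$ and with $|F(W)|\leq|W|_1$, such that
\begin{equation}\label{surface}
\big|\log\Xi(V;W)-F(W)|V|\big|\leq|\partial V|,\qquad
\big|\log\Xi(\cP_\Lambda;W)-F(W)|\Lambda|\big|\leq C|\partial\Lambda| .
\end{equation}
Setting $W$ to zero on all polymers with $|\bar\gamma|>1/\alpha$ changes $F(W)$
by at most $\alpha|W|_1$.
\end{lem}

\begin{proof}
If $T(\gamma')$ avoids $\supp\gamma$, then $\gamma$ and $\gamma'$ are
compatible. Therefore
\[
\sum_{\gamma'\text{ incompatible with }\gamma}|W(\gamma')|e^{|\gamma'|}
\leq|\gamma|\,|W|_1\leq|\gamma| .
\]
This is the Koteck\'y--Preiss condition \cite{KP}. Under it, $\log\Xi(\cP;W)$
is the absolutely convergent sum of the Mayer terms $\varphi(\mathbf c)$ over
the multisets $\mathbf c$ of polymers of $\cP$ which are connected under
incompatibility. Moreover
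$\sum_{\mathbf c\ni\gamma}|\varphi(\mathbf c)|\leq|W(\gamma)|e^{|\gamma|}$, see
\cite[Theorem~1]{U}.

The set $T(\mathbf c)=\bigcup_{\gamma\in\mathbf c}T(\gamma)$ is connected, and
the last bound gives
\[
\sumtr_{\mathbf c}|T(\mathbf c)|\,|\varphi(\mathbf c)|\leq|W|_1 .
\]
Define $F(W)$ as the sum of $\varphi(\mathbf c)$ over classes of translates.
The number of translates of $\mathbf c$ with all polymers in $V$ differs from
$|V|$ by at most the number of translates for which $T(\mathbf c)$ meets both
$V$ and its complement. The latter is at most $|T(\mathbf c)|\,|\partial V|$.
This proves the first bound in \eqref{surface}.

The second bound follows in the same way. Indeed, $\cP_\Lambda$ contains every
$\gamma$ with $T(\gamma)\subset\Lambda^\circ$, and no $\gamma$ with
$T(\gamma)\cap\Lambda=\emptyset$. For the last assertion, the terms removed are
those containing a polymer with $1<\alpha|\bar\gamma|\leq\alpha|T(\gamma)|$.
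\end{proof}

\subsection{The stable phases}
In this subsection $\Phi$ is real and $\|\Phi\|<4\gep_0$. A polymer is {\em
$i$-stable} if $\rho^i(\gamma)$ is defined and
$|\rho^i(\gamma)|\leq e^{8d|\gamma|}$. Let $\cU^i$ be the set of those $\Phi$
for which all polymers are $i$-stable.

\begin{pro}\label{p_stable}
The sets $\cU^i$ are relatively closed and cover the ball. For all $j$ and $V$,
\begin{equation}\label{upper}
|Z^j(V)|\leq\exp\big\{P(\Phi)|V|+2|\partial V|\big\}.
\end{equation}
If $\Phi\in\cU^i$, then $P(\Phi)=F(W^i)$ and
\begin{equation}\label{lower}
Z^i(V)\geq\exp\big\{P(\Phi)|V|-|\partial V|\big\}.
\end{equation}
\end{pro}

\begin{proof}
The last assertion follows from \eqref{pressure}, \eqref{ZXi}, \eqref{true} and
Lemmas~\ref{l_weights} and~\ref{l_cluster}. By \eqref{lower}, each denominator
of $\rho^i(\gamma)$ is bounded away from zero on $\cU^i$. Hence $\cU^i$ is
relatively closed.

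Let $\widehat W^i$ equal $W^i$ on the $i$-stable polymers and zero on the
others. Then $|\widehat W^i|_1\leq1/4$. Put
\[
f_i=F(\widehat W^i),\qquad f=\max_if_i,\qquad\alpha_i=f-f_i .
\]
Call $\gamma$ {\em $i$-small} if $\alpha_i|\bar\gamma|\leq1$, and {\em
$i$-large} otherwise. We prove by induction on $|V|$ that, for all $i$,
\begin{equation}\label{ind}
\text{the $i$-small polymers in $V$ are $i$-stable, and}\quad
|Z^i(V)|\leq e^{f|V|+2|\partial V|}.
\end{equation}
We shall use that at most $2d|\gamma|$ bonds leave $\supp\gamma$.

Let $\gamma$ be an $i$-small polymer in $V$, and let $H$ be one of its holes.
Every polymer in $H$ is $i$-small, hence $i$-stable by induction. So
$Z^i(H)=\Xi(H;\widehat W^i)\geq e^{f_i|H|-|\partial H|}$. Applying the
induction hypothesis to the numerators, we get
\[
|\rho^i(\gamma)|\leq\exp\{\alpha_i|\bar\gamma|+6d|\gamma|\}
\leq e^{8d|\gamma|}.
\]
This is the first half of \eqref{ind}.

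Let $W_{\rm s}$ be the restriction of $\widehat W^i$ to the $i$-small polymers.
Let $W_{\rm l}$ equal $|w^i(\gamma)|e^{8d|\gamma|}$ on the $i$-large polymers
and zero on the others, and put $\tilde f=F(W_{\rm l})$. As $W_{\rm l}\geq0$,
Lemma~\ref{l_cluster} gives
\[
0\leq\tilde f\leq\alpha_i/4,\qquad
F(W_{\rm s})\leq f_i+\alpha_i/4\leq f-\tilde f .
\]
In \eqref{rec}, fix the $i$-large polymers and sum over the $i$-small ones.
This yields
\[
Z^i(V)=\sum_\Gamma\Xi(V_\Gamma;W_{\rm s})
\prod_{\gamma\in\Gamma}\Big(w^i(\gamma)\prod_HZ^{i+s_\gamma(H)}(H)\Big),
\qquad V_\Gamma=V\setminus\bigcup_{\gamma\in\Gamma}\bar\gamma ,
\]
where $\Gamma$ now runs over the mutually external families of $i$-large
polymers in $V$. By \eqref{surface}, the induction hypothesis and $|f|\leq1$,
\begin{equation}\label{almost}
|Z^i(V)|\leq e^{f|V|+|\partial V|}\sum_\Gamma e^{-\tilde f|V_\Gamma|}
\prod_{\gamma\in\Gamma}|w^i(\gamma)|e^{5d|\gamma|}.
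\end{equation}
On the other hand, \eqref{surface} for $W_{\rm l}$ gives
\begin{align*}
e^{\tilde f|V|+|\partial V|}\geq\Xi(V;W_{\rm l})
&=\sum_\Gamma\prod_{\gamma\in\Gamma}
\Big(W_{\rm l}(\gamma)\prod_H\Xi(H;W_{\rm l})\Big)\\
&\geq\sum_\Gamma\prod_{\gamma\in\Gamma}
|w^i(\gamma)|\,e^{5d|\gamma|+\tilde f|\bar\gamma|}.
\end{align*}
So the sum in \eqref{almost} is at most $e^{|\partial V|}$, and \eqref{ind} is
proved.

Choose $i$ with $\alpha_i=0$. All polymers are then $i$-small, so
$\Phi\in\cU^i$ and $f=F(W^i)=P(\Phi)$. Thus \eqref{ind} gives \eqref{upper}.
\end{proof}

\subsection{Dependence on the interaction}\label{ss_reg}
From now on we intersect the sets $\cU^i$ with the ball $\|\Phi\|<\gep_0$. A
phase which is stable at $\Phi$ may be unstable arbitrarily close to $\Phi$.
However, each single polymer remains under control in a neighborhood whose
radius is no worse than exponentially small in $|\gamma|$.

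\begin{lem}\label{l_complex}
There is $K_1=K_1(d,q)\geq8d$ with the following property. For
$\Phi\in\cU^i$, the function $\rho^i(\gamma)$ is holomorphic and bounded by
$e^{K_1|\gamma|}$ in the complex ball of radius $\gep_0e^{-K_1|\gamma|}$ around
$\Phi$.
\end{lem}

\begin{proof}
Let $H$ be a hole of $\gamma$. Let $\Phi'=\Phi_1+\sqrt{-1}\,\Phi_2$, with
$\Phi_1,\Phi_2$ real and $\Phi_2\neq0$, satisfy
$\|\Phi'-\Phi\|\leq\gep_0|H|^{-2}$. On the upper half disk
$|\zeta|\leq|H|^{-1}$ consider
\[
G(\zeta)=e^{-P(\Phi)|H|-2|\partial H|}\,
Z^j_{\Phi_1+\zeta\gep_0\Phi_2/\|\Phi_2\|}(H).
\]
The Lipschitz constant of $P$ is at most $L^d\leq1/\gep_0$. So \eqref{upper}
gives $|G|\leq e^2$ on the diameter. By Lemma~\ref{l_weights},
\[
|Z^j(H)|\leq\prod_{\gamma'\text{ in }H}\Big(1+\sum_k|w^k(\gamma')|\Big)
\leq e^{q|H|/4}
\]
throughout the complex ball of radius $4\gep_0$. Hence $|G|\leq e^{q|H|}$ on
the arc. The interaction $\Phi'$ corresponds to $\zeta=\sqrt{-1}\,y$ with
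$y\leq|H|^{-2}$. Seen from this point, the arc has harmonic measure
$\frac4\pi\arctan(y|H|)\leq2/|H|$. Since $\log|G|$ is subharmonic,
\[
|Z^j_{\Phi'}(H)|\leq C_1e^{P(\Phi)|H|+2|\partial H|},\qquad C_1=e^{2+2q}.
\]
By continuity this also holds when $\Phi_2=0$.

The Schwarz lemma and \eqref{lower} now show that
\[
|Z^i_{\Phi'}(H)|\geq\tfrac12e^{P(\Phi)|H|-|\partial H|}
\qquad\text{if}\quad
\|\Phi'-\Phi\|\leq\frac{\gep_0}{4C_1|H|^2e^{3|\partial H|}} .
\]
In this ball the factor of $\rho^i(\gamma)$ attached to $H$ is at most
$2C_1e^{3|\partial H|}$. To conclude, note that
$\sum_H|\partial H|\leq2d|\gamma|$ and $|H|\leq|\bar\gamma|\leq|\gamma|^d$.
\end{proof}

The constant $K_1$ does not depend on $K$ or $L$. We set $K=3K_1+1$.

\begin{pro}\label{p_tangent}
For $\Phi\in\cU^i$ there is a subgradient $\ell^i_\Phi$ of $\psi$ at $\Phi$
such that
\begin{equation}\label{lip}
\|\ell^i_\Phi-\ell^i_{\Phi'}\|\leq C\|\Phi-\Phi'\|,\qquad
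\Phi,\Phi'\in\cU^i .
\end{equation}
\end{pro}

\begin{proof}
We drop the index $i$ from $w,\rho,W$. Constants may now depend on $\gep_0$.
For $\Phi,\Phi'\in\cU^i$, Lemma~\ref{l_complex} gives
\begin{gather*}
|\rho_\Phi(\gamma)|+\|d\rho_\Phi(\gamma)\|\leq Ce^{2K_1|\gamma|},\\
|\rho_\Phi(\gamma)-\rho_{\Phi'}(\gamma)|
+\|d\rho_\Phi(\gamma)-d\rho_{\Phi'}(\gamma)\|
\leq Ce^{3K_1|\gamma|}\|\Phi-\Phi'\| .
\end{gather*}
The first line is a Cauchy estimate. So is the second when
$\|\Phi-\Phi'\|\leq\frac12\gep_0e^{-K_1|\gamma|}$, and otherwise it follows
from the first.

By Lemma~\ref{l_weights} and Cauchy's formula, the map $\Phi\mapsto w_\Phi$ has
bounded first and second derivatives in the norm $|\cdot|_K$ on the ball of
radius $\gep_0$. Put
\[
\dot W_\Phi(\Psi)=dw_\Phi(\Psi)\,\rho_\Phi+w_\Phi\,d\rho_\Phi(\Psi).
\]
It follows that, in the norm $|\cdot|_1$, both $W_\Phi$ and $\dot W_\Phi(\Psi)$
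are bounded Lipschitz functions of $\Phi\in\cU^i$, uniformly in
$\|\Psi\|\leq1$. Also $|W_\Phi|_1\leq1/4$, and $dF$ is bounded and Lipschitz on
that ball. Hence the linear functional
\[
\ell^i_\Phi(\Psi)=L^{-d}\,dF(W_\Phi)\big[\dot W_\Phi(\Psi)\big]
\]
satisfies \eqref{lip}.

For fixed $\Lambda$ only finitely many denominators occur in \eqref{true}. So
this identity holds in a complex neighborhood of $\Phi$, and may be
differentiated at $\Phi$. By \eqref{surface}, the holomorphic functions
$|\Lambda|^{-1}\log\Xi(\cP_\Lambda;\cdot)$ converge uniformly to $F$. Their
derivatives at $W_\Phi$ therefore converge too, and
\[
|\Lambda|^{-1}\,d\log\PF^i_\Lambda(\Phi)[\Psi]\longrightarrow
L^d\ell^i_\Phi(\Psi).
\]
The convexity of $\log\PF^i_\Lambda$ and \eqref{pressure} now give
$\psi(\Phi+\Psi)\geq\psi(\Phi)+\ell^i_\Phi(\Psi)$ for all $\Psi\in\frB_a$.
\end{proof}

\subsection{Proof of Theorems \ref{thm_A} and \ref{thm_B}}

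We begin with parts (1) and (2) of Theorem~\ref{thm_A}. Fix $\Phi$ and $\Psi$.
By Proposition~\ref{p_stable} there are $i$ and $t_n\downarrow0$ with
$\Phi+t_n\Psi\in\cU^i$, and then $\Phi\in\cU^i$. By
Proposition~\ref{p_tangent},
\[
\frac{\psi(\Phi+t_n\Psi)-\psi(\Phi)}{t_n}\leq\ell^i_{\Phi+t_n\Psi}(\Psi)
\longrightarrow\ell^i_\Phi(\Psi).
\]
Since each $\ell^j_\Phi$ with $j\in I(\Phi)$ is a subgradient, we obtain
\begin{equation}\label{dir}
\lim_{t\downarrow0}\frac{\psi(\Phi+t\Psi)-\psi(\Phi)}t
=\max_{i\in I(\Phi)}\ell^i_\Phi(\Psi).
\end{equation}
By the Hahn--Banach theorem, the subgradients of $\psi$ at $\Phi$ are exactly
the convex combinations of the $\ell^i_\Phi$, $i\in I(\Phi)$. Let $\mu^i_\Phi$
be the Gibbs measure corresponding to $\ell^i_\Phi$, as in
Subsection~\ref{ss_pert}. Then $\cG(\Phi)$ is the convex hull of these
measures.

The set $\cG(0)$ has the $q$ distinct extreme points $\mu^j$. Hence
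$I(0)=\bbZ_q$ and, after renaming the indices if necessary, $\mu^i_0=\mu^i$.
Part (1) is now \eqref{lip}. Let $M_j$ be the one-body interaction
$\1_{\{\sigma_x=j\}}$. By \eqref{mstar} and \eqref{lip},
\begin{equation}\label{simplex}
\ell^i_\Phi(M_j)=m^*\1_{\{i=j\}}+\frac{1-m^*}q+O(\|\Phi\|).
\end{equation}
On a sufficiently small ball $\cU$ the measures $\mu^i_\Phi$, $i\in I(\Phi)$,
are therefore affinely independent. This proves (2).

\smallskip
We turn to (3). To see that $\cM_I$ is not empty, put $M_I=\sum_{j\in I}M_j$
and $\Phi=hM_I$, with $h>0$ small. By convexity, every $i\in I(\Phi)$ satisfies
$\ell^i_\Phi(M_I)\geq\max_j\ell^j_0(M_I)$. By \eqref{simplex} this forces
$i\in I$. The permutations of the colors in $I$ preserve $\Phi$, and so permute
its pure phases. By \eqref{simplex} again, $I(\Phi)=I$.

Let $\Phi_0\in\cM_I$. The sets $\cU^i$ are relatively closed, so
$I(\cdot)\subset I$ near $\Phi_0$. If $|I|=1$, this shows that $\cM_I$ is open.
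Otherwise fix $i_0\in I$ and put $I'=I\setminus\{i_0\}$. For $h\in\bbR^{I'}$
write $h\cdot M=\sum_{j\in I'}h_jM_j$, and let
$v^i_\Phi=(\ell^i_\Phi(M_j))_{j\in I'}$. The points $v^i_0$, $i\in I$, are the
vertices of a non-degenerate simplex in $\bbR^{I'}$. Let $\bar v$ be its
barycenter.

By \eqref{simplex} we may take $\cU$ so small that, for some $c>0$, the convex
hull of $\{v^i_\Phi:i\in I(\Phi)\}$ contains the ball of radius $c$ around
$\bar v$ when $I(\Phi)=I$, and misses $\bar v$ when $I(\Phi)\subsetneq I$.
Consider the convex function
\[
g_\Phi(h)=\psi(\Phi+h\cdot M)-h\cdot\bar v .
\]
Suppose that $\Phi+h\cdot M$ is near $\Phi_0$. By \eqref{dir}, it lies in
$\cM_I$ if and only if $h$ minimizes $g_\Phi$, and in that case
\[
g_\Phi(h')\geq g_\Phi(h)+c|h'-h|\qquad\text{for all }h' .
\]
We also have $\sup_h|g_\Phi(h)-g_{\Phi'}(h)|\leq\|\Phi-\Phi'\|$. Comparison
with $g_{\Phi_0}$ shows that, for $\Phi$ near $\Phi_0$, the function $g_\Phi$
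has a minimizer $h(\Phi)$ near $0$. It is then unique, and
$|h(\Phi)-h(\Phi')|\leq2\|\Phi-\Phi'\|/c$. Near $\Phi_0$, the set $\cM_I$ is
the zero set of $h(\cdot)$.

It remains to differentiate $h$. Put $\hat\Phi=\Phi+h(\Phi)\cdot M$ and
$\Delta=\hat\Phi'-\hat\Phi$. For every $i\in I$,
\[
\ell^i_{\hat\Phi}(\Delta)\leq\psi(\hat\Phi')-\psi(\hat\Phi)
\leq\ell^i_{\hat\Phi'}(\Delta).
\]
Together with \eqref{lip}, this gives
\[
\big(\ell^i_{\hat\Phi}-\ell^{i_0}_{\hat\Phi}\big)
\Big(\Phi'-\Phi+\big(h(\Phi')-h(\Phi)\big)\cdot M\Big)
=O\big(\|\Phi'-\Phi\|^2\big),\qquad i\in I' .
\]
The matrix
$\big((\ell^i_{\hat\Phi}-\ell^{i_0}_{\hat\Phi})(M_j)\big)_{i,j\in I'}$ is close
to $m^*$ times the identity, hence invertible. So $h$ is Fr\'echet
differentiable, and its derivative is continuous by \eqref{lip}. The derivative
is onto, since $h(\Phi+k\cdot M)=h(\Phi)-k$. At a point of $\cM_I$ its kernel
is the space described in (3). Theorem~\ref{thm_A} is proved.

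\smallskip
For Theorem~\ref{thm_B}, apply the last construction at $\Phi_0=0$ with
$I=\{+,-\}$, using the field $M$ in place of $M_j$. This is legitimate because
$\ell^\pm_\Phi(M)=\pm m^*+O(\|\Phi\|)$. It produces a $C^1$ function $h_c$ with
$h_c(\Phi)=O(\|\Phi\|)$, and gives part (2).

Let $h>h_c(\Phi)$. By convexity, every subgradient at $\Phi+hM$ takes on $M$ a
value at least $\ell^+_{\Phi+h_c(\Phi)M}(M)>0$. Hence $I(\Phi+hM)=\{+\}$,
provided that $\gep$ and $h_0$ are small. The case $h<h_c(\Phi)$ is symmetric,
and part (1) follows. Finally, if $\Phi$ has the stated symmetry, then
$\Phi-h_c(\Phi)M$ also has two pure phases. By part (1) this forces
$h_c(\Phi)=0$. \qed

\begin{thebibliography}{CDIV}

\bibitem[Al]{Al} K.S.~Alexander, Mixing properties and exponential decay for
lattice systems in finite volumes, {\em Ann. Probab.} {\bf 32} (2004).

\bibitem[BD]{BD} V.~Beffara, H.~Duminil-Copin, The self-dual point of the
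two-dimensional random-cluster model is critical for $q\geq1$, {\em Probab.
Theory Related Fields} {\bf 153} (2012).

\bibitem[BCK]{BCK} M.~Biskup, L.~Chayes, S.A.~Kivelson, On the absence of
ferromagnetism in typical 2D ferromagnets, {\em Comm. Math. Phys.} {\bf 274}
(2007).

\bibitem[Bo1]{Bo1} T.~Bodineau, Slab percolation for the Ising model, {\em
Probab. Theory Related Fields} {\bf 132} (2005).

\bibitem[Bo2]{Bo2} T.~Bodineau, Translation invariant Gibbs states for the
Ising model, {\em Probab. Theory Related Fields} {\bf 135} (2006).

\bibitem[BIV]{BIV} T.~Bodineau, D.~Ioffe, Y.~Velenik, Winterbottom construction
for finite range ferromagnetic models: An $\mathbb L_1$-approach, {\em J. Stat.
Phys.} {\bf 105} (2001).

\bibitem[BI]{BI} C.~Borgs, J.Z.~Imbrie, A unified approach to phase diagrams in
field theory and statistical mechanics, {\em Comm. Math. Phys.} {\bf 123}
(1989).

\bibitem[CDIV]{CDIV} L.~Coquille, H.~Duminil-Copin, D.~Ioffe, Y.~Velenik, On
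the Gibbs states of the noncritical Potts model on $\bbZ^2$, {\em Probab.
Theory Related Fields} {\bf 158} (2014).

\bibitem[CM]{CM} O.~Couronn\'e, R.J.~Messikh, Surface order large deviations
for 2D FK-percolation and Potts models, {\em Stochastic Process. Appl.}
{\bf 113} (2004).

\bibitem[DG]{DG} L.~D'Alimonte, L.~Gassmann, Uniform analyticity of local
observables in FK-percolation and analyticity of the Ising spontaneous
magnetisation, arXiv:2604.18558.

\bibitem[DE]{DE} H.A.M.~Dani\"els, A.C.D.~van Enter, Differentiability
properties of the pressure in lattice systems, {\em Comm. Math. Phys.} {\bf 71}
(1980).

\bibitem[DLX]{DLX} J.~Ding, Y.~Liu, A.~Xia, Long range order for
three-dimensional random field Ising model throughout the entire low
temperature regime, {\em Invent. Math.} {\bf 238} (2024).

\bibitem[DGR]{DGR} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, Exponential decay
of truncated correlations for the Ising model in any dimension for all but the
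critical temperature, {\em Comm. Math. Phys.} {\bf 374} (2020).

\bibitem[vE]{vE} A.C.D.~van Enter, A note on the stability of phase diagrams in
lattice systems, {\em Comm. Math. Phys.} {\bf 79} (1981).

\bibitem[EFS]{EFS} A.C.D.~van Enter, R.~Fern\'andez, A.D.~Sokal, Regularity
properties and pathologies of position-space renormalization-group
transformations, {\em J. Stat. Phys.} {\bf 72} (1993).

\bibitem[Ge]{Ge} H.-O.~Georgii, {\em Gibbs Measures and Phase Transitions},
2nd ed., de Gruyter (2011).

\bibitem[Gr]{Gr} G.~Grimmett, {\em The Random-Cluster Model}, Springer (2006).

\bibitem[HS]{HS} M.~Harel, Y.~Spinka, Finitary codings for the random-cluster
model and other infinite-range monotone models, {\em Electron. J. Probab.}
{\bf 27} (2022).

\bibitem[JL]{JL} J.~Jiang, S.~Lang, Phase transition in the antiferromagnetic
Ising model with external field, arXiv:2610.05184.

\bibitem[KP]{KP} R.~Koteck\'y, D.~Preiss, Cluster expansion for abstract
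polymer models, {\em Comm. Math. Phys.} {\bf 103} (1986).

\bibitem[LMP]{LMP} J.L.~Lebowitz, A.~Mazel, E.~Presutti, Liquid-vapor phase
transitions for systems with finite-range interactions, {\em J. Stat. Phys.}
{\bf 94} (1999).

\bibitem[MO]{MO} F.~Martinelli, E.~Olivieri, Approach to equilibrium of Glauber
dynamics in the one phase region I, {\em Comm. Math. Phys.} {\bf 161} (1994).

\bibitem[O]{O} S.~Ott, Weak mixing and analyticity of the pressure in the Ising
model, {\em Comm. Math. Phys.} {\bf 377} (2020).

\bibitem[Pa]{Pa} Y.M.~Park, Extension of Pirogov--Sinai theory of phase
transitions to infinite range interactions I, II, {\em Comm. Math. Phys.}
{\bf 114} (1988).

\bibitem[PS]{PS} S.A.~Pirogov, Ya.G.~Sinai, Phase diagrams of classical lattice
systems, {\em Theor. Math. Phys.} {\bf 25} (1975) and {\bf 26} (1976).

\bibitem[Pi]{Pi} A.~Pisztora, Surface order large deviations for Ising, Potts
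and percolation models, {\em Probab. Theory Related Fields} {\bf 104} (1996).

\bibitem[RS]{RS} G.~Ray, Y.~Spinka, Finitary codings for gradient models and a
new graphical representation for the six-vertex model, {\em Random Structures
Algorithms} {\bf 61} (2022).

\bibitem[Ru]{Ru} D.~Ruelle, A heuristic theory of phase transitions, {\em Comm.
Math. Phys.} {\bf 53} (1977).

\bibitem[T]{T} \'A.~Tim\'ar, Boundary-connectivity via graph theory, {\em Proc.
Amer. Math. Soc.} {\bf 141} (2013).

\bibitem[U]{U} D.~Ueltschi, Cluster expansions and correlation functions, {\em
Moscow Math. J.} {\bf 4} (2004).

\bibitem[Z]{Z} M.~Zahradn\'\i k, An alternate version of Pirogov--Sinai theory,
{\em Comm. Math. Phys.} {\bf 93} (1984).

\end{thebibliography}

\end{document}
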